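\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}

\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Prim}{\operatorname{Prim}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\dnuc}{\dim_{\rm nuc}}
\newcommand{\dr}{\operatorname{dr}}
\newcommand{\sr}{\operatorname{sr}}
\newcommand{\rr}{\operatorname{rr}}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\Aff}{\mathbb A}
\newcommand{\Ac}{\mathcal A}
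\newcommand{\Dc}{\mathcal D}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Ic}{\mathcal I}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Wc}{\mathcal W}
\newcommand{\Zc}{\mathcal Z}
\newcommand{\fr}{\mathfrak}
\newcommand{\tG}{\widetilde G}

\title[Nuclear dimension of group $C^*$-algebras]
{The $C^*$-algebras of almost connected groups have finite nuclear dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the $C^*$-algebra of every almost connected locally compact group has finite nuclear dimension.
For Lie groups the bound depends only on the dimension.
The group need not be solvable, amenable, or of type~I.
For a connected amenable Lie group, the decomposition rank is finite exactly when the group has polynomial growth.
As an application, we compute the real rank of the $C^*$-algebra of every connected Lie group, and also its stable rank, up to the alternative $1$ or $2$ when $\dim\Hom(G,\RR)\le1$.
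\end{abstract}

\maketitle

\section{Introduction}

In this paper we establish the $C^*$-algebraic counterpart of the hyperfiniteness of the von Neumann algebras of connected groups.
We show that $C^*(G)$ has finite nuclear dimension for every almost connected locally compact group~$G$, and we derive formulas for the classical ranks of $C^*(G)$.

Our starting point is the work of I.~and D.~Belti\c t\u a \cite{BB23} on simply connected solvable Lie groups whose regular representation is factorial.
All these groups generate the hyperfinite II$_\infty$ factor, and they provide primitive group $C^*$-algebras that are not of type~I.
Hyperfiniteness comes there from the theorem of Connes \cite{Co76}, which holds for all connected groups and implies that $C^*(G)$ is nuclear.
Nuclearity alone, however, gives little control of a $C^*$-algebra.
The role of hyperfiniteness in the structure theory of $C^*$-algebras is played by finiteness of the nuclear dimension $\dnuc$ of Winter and Zacharias \cite{WZ10}, and by finiteness of the more restrictive decomposition rank $\dr$ of Kirchberg and Winter \cite{KW04}.
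It is therefore natural to ask whether Connes's theorem holds in these stronger forms.

For discrete groups this question has been studied intensively.
Finitely generated virtually nilpotent groups have finite decomposition rank \cite{EGM19}, and virtually polycyclic groups have finite nuclear dimension \cite{EW24}.
For connected groups, finite nuclear dimension follows whenever $C^*(G)$ has a finite composition series of continuous-trace algebras with finite-dimensional spectra.
Such series were constructed for completely solvable groups in \cite{BB24}, but they cannot exist outside type~I.
For arbitrary connected Lie groups, Poguntke \cite{Po83} identified the simple subquotients of $C^*(G)$ with stabilized noncommutative tori.
What has been missing is control of the way these subquotients fit together.

Our main result (Theorem~\ref{main}) is that
\[
\dnuc C^*(G)+1\le 2\cdot 3^n(4n+1)
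\]
for every Lie group $G$ of dimension $n$ with finitely many components.
Since the bound does not involve the number of components, it extends to all almost connected locally compact groups.
We also prove that a connected amenable Lie group has $\dr C^*(G)<\infty$ if and only if it has polynomial growth (Theorem~\ref{drthm}).
Related results on quasidiagonality were obtained in \cite{BB18,BB21}.

The main result applies to the problem, raised by Rieffel \cite{Ri83} for the stable rank, of expressing the ranks of $C^*(G)$ through the structure of~$G$.
Let $G$ be a noncompact connected Lie group and $r=\dim\Hom(G,\RR)$.
We show in Theorem~\ref{ranks} that
\[
\rr C^*(G)=\max(1,r),\qquad
\lfloor r/2\rfloor+1\le \sr C^*(G)\le\max(2,\lfloor r/2\rfloor+1).
\]
Formulas of this kind were known for nilpotent groups \cite{AK05}, for exponential groups \cite{BB16}, and, in the case of the stable rank, for solvable groups of type~I \cite{ST97}.
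See also \cite{Br16} for the ranks of CCR algebras.
We do not determine the exact nuclear dimension, and for $r\le 1$ we do not decide in general between stable rank $1$ and~$2$.

The proof of the main result shows that $\Prim C^*(G)$ can be reduced to discrete sets by a bounded number of stratifications and fibrations over finite-dimensional spaces.
The fibrations are given first by rational invariants of coadjoint actions and then by Casimir operators.
No knowledge of the unitary dual of a semisimple group is needed.
The passage to an algebraic hull is an idea of Puk\'anszky \cite{Pu74}, also used in \cite{Po83}, and the induction over unipotent ideals follows Duflo \cite{Du82}.
Fibrewise estimates of the decomposition rank are due to Carri\'on \cite{Ca11} and were applied to discrete groups in \cite{EGM19}.

The paper is organized as follows.
Section~\ref{prelim} introduces a topological invariant that bounds the nuclear dimension, and treats simple subquotients.
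Section~\ref{nuc} contains the proof of the main result.
Section~\ref{rk} deals with the decomposition rank, the real rank and the stable rank, and returns to the groups of \cite{BB23}.

\subsection*{General notation}
Lie algebras are denoted by the lower case Gothic letters that correspond to their groups, and $H^0$ is the identity component of~$H$.
The term 1-connected means connected and simply connected.
A connected Lie group is of \emph{type}~R if all operators $\ad x$ have purely imaginary spectrum.
This is equivalent to polynomial growth \cite{Gu73,Je73}.
The compact operators are denoted by~$\Kc$ and the Jiang--Su algebra by~$\Zc$.
A \emph{subquotient} of a $C^*$-algebra $\Ac$ is an ideal of a quotient.
Subquotients correspond to the locally closed subsets of $\Prim\Ac$.

\section{Preliminaries}\label{prelim}

All $C^*$-algebras in this section are separable.
We use the following properties.
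\begin{enumerate}[(D1)]
\item Both $\dnuc$ and $\dr$ are invariant under Morita equivalence, and they do not increase on passing to ideals and quotients.
Upper bounds for them are preserved by $c_0$-direct sums and inductive limits \cite{KW04,WZ10}.
\item If $\Ic$ is an ideal of $\Ac$, then $\dnuc\Ac+1\le(\dnuc\Ic+1)+(\dnuc(\Ac/\Ic)+1)$ \cite[Prop.~2.9]{WZ10}.
\item Let $f\colon\Prim\Ac\to Y$ be a continuous map to a second countable locally compact Hausdorff space, and let $\Ac_y$ be the quotient with $\Prim\Ac_y=f^{-1}(y)$.
Then
\[
\dnuc\Ac+1\le(\dim Y+1)\sup_{y}(\dnuc\Ac_y+1),
\]
and the same inequality holds for $\dr$ (\cite[Lemma 3.1]{Ca11}, \cite[Lemma 3.3]{HSWW17}).
\end{enumerate}

\subsection*{Width}
Let $\Wc_1\subseteq\Wc_2\subseteq\cdots$ be the smallest classes of topological spaces that satisfy the following rules.
\begin{enumerate}[(W1)]
\item Discrete spaces belong to $\Wc_1$.
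\item If $U\subseteq\Omega$ is open, $U\in\Wc_k$ and $\Omega\setminus U\in\Wc_l$, then $\Omega\in\Wc_{k+l}$.
\item If $\Omega$ maps continuously to a second countable locally compact Hausdorff space of dimension at most $d$, and all fibres belong to $\Wc_k$, then $\Omega\in\Wc_{(d+1)k}$.
\end{enumerate}
The \emph{width} $w(\Ac)$ is the least $k$ with $\Prim\Ac\in\Wc_k$, or $\infty$ if there is none.
We define $w_0(\Ac)\ge w(\Ac)$ in the same way, using only (W1) and (W3).
Both numbers are Morita invariant.
If $w_0(\Ac)<\infty$, then the points of $\Prim\Ac$ are closed.

\begin{lemma}\label{width}
If every simple subquotient of $\Ac$ has nuclear dimension at most~$1$, then $\dnuc\Ac+1\le2w(\Ac)$.
If every simple subquotient has decomposition rank at most~$1$, then $\dr\Ac+1\le 2w_0(\Ac)$.
\end{lemma}

\begin{proof}
For each $k$, consider the class of spaces $\Omega$ such that $\dnuc\Ac+1\le 2k$ whenever $\Prim\Ac\cong\Omega$ and $\Ac$ satisfies the first hypothesis.
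An algebra with discrete primitive ideal space is a $c_0$-direct sum of simple algebras, and the hypothesis passes to subquotients.
By (D1)--(D3), these classes therefore satisfy (W1)--(W3), so they contain the classes $\Wc_k$.
The second assertion is proved in the same way, without (D2).
\end{proof}

\subsection*{Simple subquotients}
We use Green's form of the Mackey theory for twisted crossed products \cite[Th.~17 and 18]{Gr78}.
We also use the following consequence of \cite[Th.~3.1]{Ri80} and the stabilization theorem of \cite{PR89}.
\begin{enumerate}[(F)]
\item[(F)] If $\Prim\Ac$ is discrete, then every twisted crossed product of $\Ac$ by a finite group has a discrete primitive ideal space.
\end{enumerate}

\begin{lemma}\label{simple}
Let $G=G_0\rtimes F$, where $G_0$ is a connected Lie group and $F$ is finite.
Every simple subquotient of $C^*(G)$ has nuclear dimension at most~$1$.
If $F$ is trivial, it has decomposition rank at most~$1$.
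\end{lemma}

\begin{proof}
By \cite{Po83}, every point of $\Prim C^*(G_0)$ is locally closed, and the corresponding simple subquotient is either elementary or stably isomorphic to a simple noncommutative torus.
Such a torus has a unique trace and is an A$\TT$ algebra \cite{Ph06}.
Hence it has decomposition rank at most $1$, and it is $\Zc$-stable \cite{Wi10}.
This proves the second assertion.

Every primitive ideal of $C^*(G)=C^*(G_0)\rtimes F$ lies over an $F$-orbit in $\Prim C^*(G_0)$.
The finitely many points of this orbit are locally closed and pairwise incomparable under inclusion, so the orbit is locally closed and discrete.
It follows that a simple subquotient $\Dc$ of $C^*(G)$ is Morita equivalent to a simple subquotient of $\Dc_1\rtimes F_1$, where $\Dc_1$ is a simple subquotient of $C^*(G_0)$ and $F_1\subseteq F$ is its stabilizer.

If $\Dc_1$ is elementary, so is $\Dc$.
Otherwise $\Dc_1$ is simple, nuclear and $\Zc$-stable, with a single ray of traces.
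By \cite{Sz21}, every action of a countable amenable group on such an algebra is cocycle conjugate to its tensor product with the trivial action on~$\Zc$.
Thus $\Dc_1\rtimes F_1$ is $\Zc$-stable, and so is $\Dc$.
Simple separable nuclear $\Zc$-stable algebras have nuclear dimension at most $1$ by \cite{CETWW21,CE20}.
\end{proof}

\subsection*{Casimir operators}
The next lemma contains all that we need about semisimple groups.

\begin{lemma}\label{HC}
Let $S$ be a 1-connected semisimple Lie group.
Then $S$ is of type~{\rm I}, and the infinitesimal character is a continuous function on $\widehat S$.
The classes in $\widehat S$ with a given infinitesimal character and a given central character form a discrete subspace.
\end{lemma}

\begin{proof}
Continuity is proved in \cite{BD60}.
Let $K$ be the preimage in $S$ of a maximal compact subgroup of $\Ad(S)$.
By Harish-Chandra \cite{HC53}, the group $S$ is CCR, and only finitely many irreducible unitary representations have a given infinitesimal character and contain a given $K$-type.
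Since $K$ is compact modulo the centre of $S$, the condition of containing a given $K$-type is open among the representations with a given central character.
So every point of the subspace in question has a finite neighbourhood in it.
Points are closed because $S$ is CCR, and the assertion follows.
\end{proof}

\section{Finiteness of the nuclear dimension}\label{nuc}

In this section we bound the width of $C^*(G)$ (Proposition~\ref{widthbound}) and deduce the main result.
Until the end of the proof of that proposition, we assume that
\[
G=G_0\rtimes F,\qquad G_0\text{ is 1-connected of dimension }n,\qquad F\text{ is finite}.
\]
We begin with an equivariant version of the classical semisimple splitting.

\begin{lemma}\label{hull}
There are a connected abelian Lie group $T$ with $\dim T\le n$, a semidirect product $\tG=G_0\rtimes(T\rtimes F)$ containing $G=G_0\rtimes F$, and a discrete normal subgroup $\Gamma\subseteq\tG$ with the following properties.
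\begin{enumerate}[{\rm(i)}]
\item The group $\Gamma$ is central in $\tG^0$, and it is finitely generated of rank at most~$n$.
\item The quotient $\tG/\Gamma$ is an open subgroup of the group of real points of a linear algebraic group.
\item If $G$ is connected and of type~{\rm R}, then $\Gamma$ is finite and $\tG/\Gamma$ is compact modulo its unipotent radical.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $B\subseteq{\rm Aut}(\fr g)$ be the real Zariski closure of $\Ad(G)$.
Its Lie algebra $\fr b$ is the algebraic hull of $\ad\fr g$, so $[\fr b,\fr b]\subseteq\ad\fr g$ by Chevalley's theorem, and $\fr b$ annihilates the centre $\fr z(\fr g)$.
By \cite{Mo56} we can write $B=B_u\rtimes L$, where $B_u$ is unipotent and $L$ is reductive and contains $\Ad(F)$.
Let $T$ be the identity component of the centre of $L^0$.
It is the identity component of an algebraic torus in ${\rm GL}(\fr g)$, so $\dim T\le n$.
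It is normalized by $\Ad(F)$ and acts on the 1-connected group $G_0$.
This defines~$\tG$.

The subalgebra $\ad\fr g+\fr t$ of $\fr b$ contains $\fr l=[\fr l,\fr l]\oplus\fr t$.
It is therefore the sum of $\fr l$ and a subalgebra of $\fr b_u$, hence it is algebraic, and so it equals $\fr b$.
Thus the homomorphism
\[
q\colon\widetilde{\fr g}=\fr g\rtimes\fr t\to\fr b,\qquad q(x,y)=\ad x+y,
\]
is surjective.
Its kernel is central.
Indeed, it centralizes $\fr g$.
If $\ad x\in\fr t$ and $y\in\fr t$, then $\ad(yx)=[y,\ad x]=0$.
Hence $yx\in\fr z(\fr g)$ and $y^2x=0$, which gives $yx=0$ because $y$ is semisimple.
Consequently $\fr u:=q^{-1}(\fr b_u)$ is a nilpotent ideal of $\widetilde{\fr g}$.

The derived algebra $\fr s$ of $\ad^{-1}([\fr l,\fr l])\subseteq\fr g$ is mapped isomorphically onto $[\fr l,\fr l]$ by $\ad$.
It is therefore semisimple, centralized by $T$ and normalized by $F$.
We obtain $\widetilde{\fr g}=\fr u\rtimes(\fr s\oplus\fr t)$.
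Let $U$ and $S$ be the 1-connected groups with Lie algebras $\fr u$ and $\fr s$.
The groups $G_0\rtimes T$ and $U\rtimes(S\times T)$ are quotients of the same 1-connected group by the same central subgroup $\pi_1(T)$.
Hence
\[
\tG=U\rtimes\bigl((S\times T)\rtimes F\bigr).
\]

Let $\Gamma$ be the kernel of the action of $S$ on $\fr g$.
It acts trivially on $\widetilde{\fr g}$ and lies in the centre of $S$, which gives~(i).
The groups $S/\Gamma$ and $T$ are identity components of real algebraic subgroups of ${\rm GL}(\fr g)$.
They act algebraically on $\widetilde{\fr g}=\fr g\oplus\fr t$, hence on the unipotent group $U$.
This gives~(ii).

Under the hypothesis of (iii), the image of $G$ in each irreducible subquotient of $\fr g$ is a connected reductive group with eigenvalues of modulus one, so it is relatively compact.
Then $B$ also acts on these subquotients by compact groups.
Since $L$ acts faithfully on their direct sum, $L$ is compact.
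Thus $S$ and $T$ are compact.
\end{proof}

Put $X=\tG/G$.
We identify $X$ with $T$.
Then $\tG$ acts on $X$ by affine maps, $\tG^0$ acts by translations, and $G_0$ acts trivially.
By the imprimitivity theorem,
\begin{equation}\label{morita}
C^*(G)\text{ is Morita equivalent to }C_0(X)\rtimes\tG.
\end{equation}

We call a subgroup $H\subseteq\tG$ \emph{algebraic} if it contains $\Gamma$ and $H/\Gamma$ is open in the group of real points of its Zariski closure.
We call a connected subgroup of $\tG$ \emph{unipotent} if its image in $\tG/\Gamma$ is unipotent.
It is then closed, 1-connected, and isomorphic to that image.

A \emph{stage} is a triple $(H,C,c)$, where $H$ is algebraic, $C\subseteq G_0$ is a unipotent normal subgroup of $H$, and $c$ is an $H$-invariant unitary character of $C$.
We denote by $\Dc(H,C,c)$ the quotient of $C_0(X)\rtimes H$ that is universal for the covariant representations in which $C$ acts by~$c$.
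Thus $\Dc(\tG,\{1\},1)=C_0(X)\rtimes\tG$.

A unipotent normal subgroup $A$ of $H$ is \emph{admissible} for the stage if
\[
C\subsetneq A\subseteq G_0,\qquad [A,A]\subseteq\ker c,\qquad \fr a/\fr c\text{ is an irreducible $H$-module}.
\]
In this case the characters of $A$ that extend $c$ form a real affine space $\Aff$ of dimension $\dim A/C$.
The group $H$ acts on $\Aff$ through the coadjoint action on $\fr a^*$, which is an algebraic action of $H/\Gamma$.
So for every $a\in\Aff$, with stabilizer $H_a$, the triple $(H_a,A,a)$ is again a stage.

\begin{lemma}\label{step}
Let $A$ be admissible for $(H,C,c)$, and put $m=\dim A/C$.
Then
\[
w(\Dc(H,C,c))\le3^m\sup_{a\in\Aff}w(\Dc(H_a,A,a)).
\]
If $G$ is connected and of type~{\rm R}, then
\[
w_0(\Dc(H,C,c))\le2^m\sup_{a\in\Aff}w_0(\Dc(H_a,A,a)).
\]
\end{lemma}

\begin{proof}
The group $A$ acts trivially on $X$.
Hence $\Dc(H,C,c)$ is a twisted crossed product of $C_0(X)\otimes C_0(\Aff)$ by $H/A$.
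Every $H$-invariant locally closed set $\Omega\subseteq\Aff$ therefore defines a subquotient $\Dc_\Omega$.
Invariant relatively open subsets of $\Omega$ give ideals of $\Dc_\Omega$, and their complements give the corresponding quotients.
An invariant continuous map $f\colon\Omega\to Y$ gives a continuous map $\Prim\Dc_\Omega\to Y$ whose fibres are the spaces $\Prim\Dc_{f^{-1}(y)}$.
If $\Omega=Ha$ is a locally closed orbit, then $\Dc_\Omega$ is Morita equivalent to $\Dc(H_a,A,a)$ by \cite[Th.~17]{Gr78}.

Let $\mathbf H$ be the complex Zariski closure of $H/\Gamma$.
Repeated use of Rosenlicht's theorem \cite{Ro63} gives $\mathbf H$-invariant Zariski closed sets
\[
\Aff_\CC=Z_m\supseteq Z_{m-1}\supseteq\dots\supseteq Z_{-1}=\emptyset,\qquad\dim Z_d\le d,
\]
and regular maps $f_d\colon Z_d\setminus Z_{d-1}\to\CC^{N_d}$ whose nonempty fibres are the $\mathbf H$-orbits.
Put $\Omega_d=\Aff\cap(Z_d\setminus Z_{d-1})$.
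The closure $Y_d$ of $f_d(\Omega_d)$ is semialgebraic, of real dimension at most~$d$.
A fibre of $f_d\colon\Omega_d\to Y_d$ is the set of real points of an $\mathbf H$-orbit.
It is therefore a finite union of $H$-orbits, each open in the fibre.

Let $k$ be the first supremum in the statement.
Apply (W3) to the map from a fibre to its finite discrete set of orbits, and then to $f_d$.
This gives $w(\Dc_{\Omega_d})\le(d+1)k$.
By (W2),
\[
w(\Dc(H,C,c))\le\sum_{d=0}^m(d+1)k\le3^mk.
\]

Now let $G$ be connected and of type~R.
By Lemma~\ref{hull}(iii), $H$ has a cocompact unipotent normal subgroup.
This subgroup acts trivially on the irreducible module $\fr a/\fr c$, so it acts on $\Aff$ by translations.
These translations form an $H$-submodule of $(\fr a/\fr c)^*$.
Hence either $H$ is transitive on $\Aff$, or it acts through a compact group.
In both cases $\Aff/H$ is a locally compact Hausdorff space of dimension at most $m$.
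One application of (W3) gives the second inequality, since $m+1\le2^m$.
\end{proof}

\begin{lemma}\label{terminal}
If a stage $(H,C,c)$ has no admissible subgroup, then
\[
w_0(\Dc(H,C,c))\le4n+1.
\]
\end{lemma}

\begin{proof}
Step 1: reduction to a reductive Lie algebra.
Let $\fr m$ be the intersection of $\fr g$ with the Lie algebra of the unipotent radical of $H/\Gamma$, and let $M$ be the corresponding unipotent normal subgroup of $H$.
Then $C\subseteq M\subseteq G_0$.
Since $[\widetilde{\fr g},\widetilde{\fr g}]\subseteq\fr g$, we also have $[\fr h,\operatorname{rad}\fr h]\subseteq\fr m$.
Thus $Q:=H/M$ has a reductive Lie algebra.

Write $c(\exp x)=e^{i\gamma(x)}$, and let $\fr z/\fr c$ be the centre of $\fr m/\fr c$.
The form $\gamma([\cdot,\cdot])$ on $\fr z/\fr c$ is $H$-invariant.
It is nondegenerate, since an irreducible submodule of its radical would give an admissible subgroup.
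Put
\[
\fr z'=\{x\in\fr m\mid\gamma([x,\fr z])=0\}.
\]
This is an ideal of $\fr m$ by the Jacobi identity, and nondegeneracy gives $\fr z+\fr z'=\fr m$ and $\fr z\cap\fr z'=\fr c$.
An ideal of the nilpotent algebra $\fr m/\fr c$ that meets the centre trivially is zero.
Hence $\fr z=\fr m$.

By the Stone--von Neumann theorem, $M$ has exactly one irreducible representation in which $C$ acts by $c$, and the corresponding quotient of $C^*(M)$ is elementary.
Since $M$ acts trivially on $X$, the Mackey theory \cite[Th.~18]{Gr78} shows that $\Dc(H,C,c)$ is Morita equivalent to
\[
\Ec:=C_0(X)\rtimes_\sigma Q
\]
for some Borel $2$-cocycle $\sigma\colon Q\times Q\to\TT$.

Step 2: realization of $\Ec$ by a group.
Let $Q^\sigma$ be the central extension of $Q$ by $\TT$ defined by $\sigma$.
The functions $t\chi$ on $X=T$, with $t\in\TT$ and $\chi\in\widehat T$, form a group that is preserved by $Q$.
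Take its semidirect product with $Q^\sigma$ and identify the two central circles.
We obtain a Lie group $P$ with a central circle $\TT$ such that
\[
P/\TT=\widehat T\rtimes Q.
\]
Since $C_0(X)=C^*(\widehat T)$, the algebra $\Ec$ is the quotient $C^*(P)_{\rm id}$ of $C^*(P)$ on which $\TT$ acts by the identity character.

We regard $\Gamma$ as a subgroup of $Q$ and put $Q'=\Gamma Q^0$.
This is a normal subgroup of finite index in $Q$.
It centralizes $\Gamma$ and acts on $X$ by translations, so it acts trivially on $\widehat T$.
Let $Z(Q')$ be its centre.
Let $P'$ and $R$ be the preimages in $P$ of $\widehat T\times Q'$ and $\widehat T\times Z(Q')$, respectively.
Both are normal in $P$, the group $P/P'$ is finite, and $R/\TT$ is abelian.

Let $S_1$ be the 1-connected semisimple group with Lie algebra $[\fr q,\fr q]$.
Central extensions of semisimple Lie algebras split uniquely, so there is a canonical homomorphism $S_1\to P'$, which is equivariant under conjugation by $P$.
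The commutators of $S_1$ with $R$ lie in $\TT$.
They are trivial because $S_1$ is perfect.
We thus have a surjective homomorphism
\[
S_1\times R\to P',
\]
and it maps the centre of $S_1$ into the centre $Z(R)$ of $R$.
Consequently $\Ec':=C^*(P')_{\rm id}$ is a quotient of $C^*(S_1)\otimes C^*(R)_{\rm id}$.
As $S_1$ is of type~I, $\Prim\Ec'$ is a closed subset of $\widehat{S_1}\times\Prim C^*(R)_{\rm id}$.

Step 3: a map with discrete fibres.
Let $Y_1$ be the space of infinitesimal characters of $S_1$.
Let $Y_2$ be the space of characters of $Z(R)$ that extend the identity character of $\TT$.

The central character map $\Prim C^*(R)_{\rm id}\to Y_2$ is continuous.
It is also injective, as is well known.
Indeed, let $\tau$ be a representation with central character $\zeta\in Y_2$.
Then $\tau\otimes\eta\simeq\tau$ for all characters $\eta=[x,\cdot]$ with $x\in R$, and these are dense in the dual of $R/Z(R)$.
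So $\tau$ is weakly equivalent to $\tau\otimes L^2(R/Z(R))$, which is a multiple of the representation induced from~$\zeta$.

We obtain a continuous map
\[
f\colon\Prim\Ec'\to Y:=Y_1\times Y_2.
\]
On a fibre of $f$, the second coordinate in $\widehat{S_1}\times\Prim C^*(R)_{\rm id}$ is fixed.
So are the infinitesimal character and the central character of the first coordinate.
By Lemma~\ref{HC}, the fibres of $f$ are discrete.

We now estimate $\dim Y$.
The real dimension of $Y_1$ is twice the rank of $[\fr q,\fr q]_\CC$, so it is at most $\dim[\fr q,\fr q]$.
The group $Z(Q')/\Gamma$ is closed in the centre of $Q'/\Gamma$.
Since $Q'/\Gamma$ is the identity component of a real algebraic group, that centre has finitely many components, and its Lie algebra is $\fr z(\fr q)$.
Hence the dual of $R/\TT=\widehat T\times Z(Q')$ is a Lie group of dimension at most $\dim T+\operatorname{rank}\Gamma+\dim\fr z(\fr q)$.
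The space $Y_2$ is homeomorphic to a quotient group of this dual.
Therefore
\[
\dim Y\le\dim\fr q+\dim T+\operatorname{rank}\Gamma\le2n+n+n=4n.
\]

Step 4: the finite extension.
The group $P$ acts on $Y$ by conjugation, $P'$ acts trivially, and $f$ is equivariant.
Let $\overline Y$ be the quotient of $Y$ by the finite group $P/P'$.
It is a locally compact Hausdorff space with $\dim\overline Y=\dim Y$.
The algebra $\Ec$ is a twisted crossed product of $\Ec'$ by $P/P'$, so $f$ induces a continuous map $\Prim\Ec\to\overline Y$.
Each of its fibres is the primitive ideal space of a twisted crossed product by $P/P'$ of a quotient of $\Ec'$ with discrete primitive ideal space.
By (F), these fibres are discrete.
Rules (W1) and (W3) now give $w_0(\Ec)\le4n+1$.
\end{proof}

\begin{proposition}\label{widthbound}
We have $w(C^*(G))\le3^n(4n+1)$.
If $G$ is connected and of type~{\rm R}, then $w_0(C^*(G))\le2^n(4n+1)$.
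\end{proposition}

\begin{proof}
We claim that
\[
w(\Dc(H,C,c))\le3^{n-\dim C}(4n+1)
\]
for every stage.
Since $C\subseteq G_0$, we may use descending induction on $\dim C$.
If there is no admissible subgroup, Lemma~\ref{terminal} applies.
Otherwise Lemma~\ref{step} reduces the claim to stages with larger $\dim C$.
Now take the stage $(\tG,\{1\},1)$ and use \eqref{morita}.
The second assertion is proved in the same way.
\end{proof}

\begin{theorem}\label{main}
The $C^*$-algebra of every almost connected locally compact group has finite nuclear dimension.
More precisely, put $\beta(n)=2\cdot3^n(4n+1)-1$.
\begin{enumerate}[{\rm(i)}]
\item If $G$ is a Lie group of dimension $n$ with finitely many components, then $\dnuc C^*(G)\le\beta(n)$.
\item If $G$ is almost connected and $K$ is a compact normal subgroup such that $G/K$ is a Lie group of dimension $n$, then $\dnuc C^*(G)\le\beta(n+1)$.
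\end{enumerate}
The same bounds hold for the reduced $C^*$-algebras.
\end{theorem}

\begin{proof}
(i) There is a finite subgroup $F\subseteq G$ that meets every component \cite{Le68}.
Let $G_0$ be the universal cover of $G^0$.
Then $G$ is a quotient of $G_0\rtimes F$, so $C^*(G)$ is a quotient of $C^*(G_0\rtimes F)$.
The bound follows from (D1), Lemmas \ref{width} and \ref{simple}, and Proposition~\ref{widthbound}.

(ii) Assume first that $G$ is a Lie group.
The space $\widehat K$ is discrete, and the stabilizer $G_\tau$ of each $\tau\in\widehat K$ is open.
By the Mackey theory, $C^*(G)$ is a $c_0$-direct sum of algebras that are Morita equivalent to twisted group algebras of the groups $G_\tau/K$.
Each of these is a quotient of the $C^*$-algebra of a central extension of $G_\tau/K$ by $\TT$.
That extension is a Lie group of dimension $n+1$ with finitely many components, so (i) and (D1) apply.

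In general, the Gleason--Yamabe theorem provides a subgroup $K$ as in (ii), as well as a decreasing net of arbitrarily small compact normal subgroups $K_i\subseteq K$ with Lie quotients.
The algebras $C^*(G/K_i)$ form an increasing net of direct summands of $C^*(G)$ with dense union.
Each has nuclear dimension at most $\beta(n+1)$ by the previous paragraph, and this bound passes to the inductive limit.

The last assertion holds because the reduced algebra is a quotient of $C^*(G)$.
\end{proof}

\section{Decomposition rank, real rank and stable rank}\label{rk}

In this section $G$ is a connected Lie group.
We first determine when the decomposition rank of an amenable group is finite.
We then use Theorem~\ref{main} to compute the real and stable ranks, and we end with examples.

Let $\mathcal T_0$ be the Wiener--Hopf algebra.
Its unitization is the Toeplitz algebra, so it contains a nonunitary isometry.
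Moreover, $\mathcal T_0$ is Morita equivalent to the crossed product $C_0((-\infty,\infty])\rtimes\RR$ for the action by translations \cite{Ri82}.

\begin{lemma}\label{toeplitz}
If $G$ is amenable and not of type~{\rm R}, then some subquotient of $C^*(G)$ is Morita equivalent to $\mathcal T_0$.
\end{lemma}

\begin{proof}
Put $\fr n=[\fr g,\operatorname{rad}\fr g]$.
This is a nilpotent ideal, and by amenability $\fr g/\fr n$ is the direct sum of its centre and a compact semisimple algebra.
Some $\ad x$ has an eigenvalue with nonzero real part.
Such an eigenvalue must occur on $\fr n$, hence one occurs on the $\fr g/\fr n$-module $\fr n/[\fr n,\fr n]$.
We may take $x$ central modulo $\fr n$, because the compact part contributes only imaginary eigenvalues.
The primary decomposition of $\ad x$ then gives an irreducible quotient module $V=\fr n/\fr k$ of $\fr n/[\fr n,\fr n]$ on which $x$ acts as a real or complex scalar with nonzero real part.

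The adjoint action of $G$ preserves the affine subspace $x+V$ of $\fr g/\fr k$.
Since $\ad x$ is invertible on $V$, the subgroup $\exp\fr n$ acts on it by all translations.
So $G$ maps onto $V\rtimes H$, where $H$ is the image of $G$ in ${\rm GL}(V)$.
The group $H$ is the product of a compact group and a connected central group of scalars.
The latter is a connected Lie subgroup of $\CC^\times$, hence closed.
It follows that $H=K\times\RR$, where $K$ is compact and $\RR$ acts by $e^{t\ad x}$, and that $H$ acts by similarities of a Euclidean norm.

Thus $C_0(V^*)\rtimes H$ is a quotient of $C^*(G)$.
Its corner for the trivial representation of $K$ is $C_0(V^*/K)\rtimes\RR$.
The closure of a nonzero $\RR$-orbit in $V^*/K$ is equivariantly homeomorphic to $(-\infty,\infty]$.
Since a corner is Morita equivalent to the ideal it generates, the lemma follows.
\end{proof}

\begin{theorem}\label{drthm}
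For a connected amenable Lie group $G$ of dimension $n$, the following are equivalent.
\begin{enumerate}[{\rm(i)}]
\item $C^*(G)$ has finite decomposition rank.
\item Every quotient of $C^*(G)$ is quasidiagonal.
\item $G$ has polynomial growth.
\end{enumerate}
In that case $\dr C^*(G)+1\le2^{n+1}(4n+1)$.
\end{theorem}

\begin{proof}
Algebras of finite decomposition rank are quasidiagonal \cite{KW04}, so (i) implies~(ii).
If (iii) fails, Lemma~\ref{toeplitz} gives a quotient $\Ac$ of $C^*(G)$ such that $\mathcal T_0$ embeds in $\Ac\otimes\Kc$.
The unitization of $\Ac\otimes\Kc$ then contains a nonunitary isometry, so $\Ac$ is not quasidiagonal.
If (iii) holds, the universal cover of $G$ is of type~R.
Then (i) and the bound follow from (D1), Lemmas \ref{width} and \ref{simple}, and Proposition~\ref{widthbound}.
\end{proof}

\begin{remark}
Amenability cannot be omitted.
If $G$ is 1-connected and semisimple, then $\tG=G$ and the stage $(G,\{1\},1)$ has no admissible subgroup.
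Hence $\dr C^*(G)<\infty$ by Lemmas \ref{width}, \ref{simple} and \ref{terminal}.
\end{remark}

We turn to the other ranks.
Call a column $a=(a_1,\dots,a_m)^{\top}$ over a unital $C^*$-algebra \emph{unimodular} if $a^*a=\sum a_i^*a_i$ is invertible.
By definition, $\sr\Ac\le m$ if the unimodular columns of length $m$ over the unitization are dense.
Likewise, $\rr\Ac\le m-1$ if this holds within the columns with self-adjoint entries.
Neither rank increases on passing to a quotient.

We need two properties of a separable $C^*$-algebra $\Ic$ of finite nuclear dimension.
Both follow from the comparison theorem of Robert \cite{Ro11} together with \cite{OPR12}.
\begin{enumerate}[(R1)]
\item If $\Ic$ has no nonzero unital quotient and no nonzero bounded trace, then $\Ic$ is stable.
\item If $\Ic$ is stable, it has the corona factorization property \cite{KN06}.
That is, for every full positive element $p$ of $M(\Ic)/\Ic$ there is $x$ with $x^*px=1$.
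\end{enumerate}

\begin{proposition}\label{stable}
Let $\Ic\subseteq C^*(G)$ be the intersection of the kernels of the finite-dimensional unitary representations of $G$.
Then $\Ic$ is stable, and
\[
C^*(G)/\Ic\cong C_0(\RR^r)\otimes C^*(K),
\]
where $r=\dim\Hom(G,\RR)$ and $K$ is a compact group.
\end{proposition}

\begin{proof}
By the Freudenthal--Weil theorem, the largest quotient of $G$ whose points are separated by finite-dimensional unitary representations is $\RR^r\times K$, with $K$ compact.
All irreducible representations of that group are finite-dimensional, which gives the description of $C^*(G)/\Ic$.

By Theorem~\ref{main} and (D1), $\Ic$ has finite nuclear dimension, so we may use (R1).
A nonzero bounded trace on $\Ic$ would give a representation of $G$ that generates a finite von Neumann algebra and is nondegenerate on $\Ic$.
This is impossible, since such representations of connected groups are direct integrals of finite-dimensional ones \cite{KS52}.
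A nonzero unital quotient of $\Ic$ would give an irreducible representation $\pi$ of $G$ with $1\in\pi(\Ic)$.
Then $\pi$ is norm continuous, hence finite-dimensional by \cite{Si52}.
This contradicts $\pi(\Ic)\ne0$.
\end{proof}

\begin{lemma}\label{perturb}
Let $\Ac$ be a separable $C^*$-algebra with a stable ideal $\Ic$ of finite nuclear dimension.
Assume that all irreducible representations of $\Ac/\Ic$ are finite-dimensional.
Then
\[
\sr\Ac\le\max(2,\sr(\Ac/\Ic)),\qquad\rr\Ac\le\max(1,\rr(\Ac/\Ic)).
\]
\end{lemma}

\begin{proof}
We may assume that $\Ic\ne0$ and that $\Ac$ is unital.
Let $m\ge2$, and let $a\in\Ac^m$ be a column whose image $\dot a$ over $\Ac/\Ic$ is unimodular.
It suffices to approximate $a$ by unimodular columns, with self-adjoint entries if $a$ has self-adjoint entries.

The projection
\[
p=1-\dot a(\dot a^*\dot a)^{-1}\dot a^*\in M_m(\Ac/\Ic)
\]
has rank $(m-1)k>0$ in every irreducible representation of $\Ac/\Ic$ of dimension~$k$.
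So it is full, and so is its image in the corona algebra of $M_m(\Ic)$.
Take $x$ as in (R2), and lift the first column of $px$ to a column $v\in M(\Ic)^m$ with $\|v\|\le1$.
Then
\[
v^*v-1\in\Ic,\qquad a^*v\in\Ic.
\]

Choose $\eta>0$ with $\dot a^*\dot a\ge\eta^2$, and put $e=(1-\eta^{-2}a^*a)_+^{1/2}\in\Ic$.
Since $\Ic$ is stable, there are isometries $s_j\in M(\Ic)$ with $ys_j\to0$ for every $y\in\Ic$.
Put $b=vs_je\in\Ic^m$.
Let $z=0$ in the case of the stable rank, and let $z=(b_1^*,\dots,b_m^*)^\top$ in the case of the real rank.
Then $\|b\|\le1$ and $\|z\|\le\sqrt m$.
As $j\to\infty$ we have
\[
b^*b\to e^2,\qquad a^*b\to0,\qquad z^*b\to0.
\]
The last limit holds because $b_ib_i=v_is_j(ev_is_j)e$ and $ev_i\in\Ic$.

Fix $\delta>0$ with $2(1+\sqrt m)^2\delta^2\le\eta^2$, and put $a'=a+\delta(b+z)$.
In the case of the real rank, $a'$ has self-adjoint entries.
We have
\[
a'^*a'=(a+\delta z)^*(a+\delta z)+\delta^2e^2+o(1)\qquad(j\to\infty).
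\]
Let $\xi$ be a unit vector in a faithful unital representation of $\Ac$.
If $\|a\xi\|\ge(1+\sqrt m)\delta$, then $\|(a+\delta z)\xi\|\ge\delta$.
Otherwise $\|e\xi\|^2\ge1-\eta^{-2}\|a\xi\|^2\ge1/2$.
Hence
\[
(a+\delta z)^*(a+\delta z)+\delta^2e^2\ge\delta^2/2
\]
for every $j$, and $a'$ is unimodular for large $j$.
Finally, $\|a'-a\|\le(1+\sqrt m)\delta$, and $\delta$ can be taken arbitrarily small.
\end{proof}

\begin{theorem}\label{ranks}
Let $G$ be a connected Lie group and $r=\dim\Hom(G,\RR)$.
\begin{enumerate}[{\rm(i)}]
\item If $G$ is compact, then $\rr C^*(G)=0$.
Otherwise $\rr C^*(G)=\max(1,r)$.
\item If $r\ge2$, then $\sr C^*(G)=\lfloor r/2\rfloor+1$.
\item If $r\le1$, then $\sr C^*(G)\le2$.
Equality holds if $G$ is amenable and does not have polynomial growth.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\Ic$ be as in Proposition~\ref{stable}.
The quotient $C^*(G)/\Ic$ is a $c_0$-direct sum of matrix algebras over $C_0(\RR^r)$, one of which is $C_0(\RR^r)$ itself.
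It therefore has stable rank $\lfloor r/2\rfloor+1$ by \cite{Ri83} and real rank $r$ by \cite{NOP01}.
These numbers are lower bounds for the ranks of $C^*(G)$.
The upper bounds follow from Theorem~\ref{main}, Proposition~\ref{stable} and Lemma~\ref{perturb}.

By \cite{Ka93}, a connected group has $\rr C^*(G)=0$ if and only if it is compact.
This completes~(i).
Stable rank one passes to subquotients and is Morita invariant, while $\sr\mathcal T_0>1$.
So the last assertion of (iii) follows from Lemma~\ref{toeplitz}.
\end{proof}

\begin{corollary}\label{factor}
Let $G$ be a nontrivial 1-connected solvable Lie group whose regular representation is factorial, and let $r=\dim\fr g/[\fr g,\fr g]$.
Then the primitive algebra $C^*(G)$ has finite nuclear dimension and infinite decomposition rank.
Moreover,
\[
\rr C^*(G)=r,\qquad\sr C^*(G)=\max(2,\lfloor r/2\rfloor+1).
\]
\end{corollary}

\begin{proof}
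The zero ideal is primitive by \cite[Lemma 3.8]{BB23}.
It is not maximal, because $G$ is nontrivial and has the trivial representation.
So $\Prim C^*(G)$ has a point that is not closed, and $w_0(C^*(G))=\infty$.
By Proposition~\ref{widthbound}, $G$ is not of type~R.
Since $r\ge1$, the assertions follow from Theorems \ref{main}, \ref{drthm} and \ref{ranks}.
\end{proof}

\begin{example}
The Mautner group is $\CC^2\rtimes\RR$, where $t\in\RR$ acts by $(e^{it},e^{i\theta t})$ with $\theta$ irrational.
It is not of type~I and has polynomial growth.
Its $C^*$-algebra has finite decomposition rank and real rank~$1$.

The $10$-dimensional group of \cite[Ex.~4.3]{BB23} has open coadjoint orbits and is not of type~I.
It is the semidirect product of a Heisenberg group by an invertible derivation with a nonzero real eigenvalue.
So $r=1$, and the group is not of type~R.
Its $C^*$-algebra has finite nuclear dimension, infinite decomposition rank, real rank~$1$ and stable rank~$2$.
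\end{example}

\end{document}
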